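\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}

\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathcal{Z}}
\DeclareMathOperator{\Var}{Var}

\title[The minimum number of monochromatic products]{The minimum number of monochromatic products for three or more colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Give each of $1,2,\ldots,N$ one of $k$ colors. How few of these integers can be products of two numbers of the same color? Erd\H{o}s and S\'ark\"ozy studied this multiplicative form of a conjecture of Roth in 1990, and they placed the minimum between two functions of the form $N(\log N)^{-c}$. We determine its order of magnitude for every fixed $k\ge3$. It is
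\[
 \frac{N}{(\log N)^{\delta}(\log\log N)^{\gamma}},\qquad
 \gamma=\frac32-\frac{\log\log2}{2\log2}=1.7643\ldots,
\]
where $\delta=0.0860\ldots$ is the multiplication table constant. Since $\gamma>\frac32$, three colors give asymptotically fewer products than the multiplication table, while any fixed number of further colors gains only a constant factor. The lower bound rests on a Ramsey theorem for two Brownian motions conditioned to have a positive sum.
\end{abstract}

\maketitle

\section{Introduction}\label{secintro}

Roth conjectured that, in every finite coloring of the positive integers, the sums of two distinct integers of the same color make up a proportion of all integers that is bounded below by an absolute constant. Erd\H{o}s, S\'ark\"ozy, and S\'os \cite{ESS} proved this, and Erd\H{o}s and S\'ark\"ozy \cite{ES} then turned to products. Call $n$ a \emph{monochromatic product} if $n=ab$ with $a$ and $b$ of the same color. Erd\H{o}s and S\'ark\"ozy showed that the monochromatic products of a fixed coloring have positive lower density, and that three colors suffice to make this density arbitrarily small. Campbell \cite{Campbell} recently showed that two colors also suffice, answering their question.

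Behind such constructions lies a finite extremal problem. Let
\[
 B_k(N)=\min_{\mathcal C}\ \#\{n\le N: n\text{ is a monochromatic product for }\mathcal C\},
\]
where $\mathcal C$ runs over all $k$-colorings of $\{1,\ldots,N\}$. It is shown in \cite{ES} that this minimum lies between $N(\log N)^{-\alpha}$ and $N(\log N)^{-\beta}$ for certain constants $\alpha>\beta>0$. The best bounds that we can extract from the literature come from two works of Ford. If the integers exceeding $\sqrt N$ get a color of their own, then every monochromatic product up to $N$ lies in the $\sqrt N\times\sqrt N$ multiplication table, whose size was determined up to constant factors in \cite{FordAnnals} (see also \cite{FordShort}). In the other direction, one can apply the Cauchy--Schwarz inequality to the largest color class in the set of small multiplicative energy constructed in \cite[\S3]{FordExtremal}. For $k\ge2$, this gives
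\begin{equation}\label{known}
 \frac{N}{(\log N)^\delta(\log\log N)^{7}}\ll_k B_k(N)\ll\frac{N}{(\log N)^\delta(\log\log N)^{3/2}},
\end{equation}
where $\delta=1-\frac{1+\log\log2}{\log2}$. It is natural to guess that the multiplication table gives the true order. We show that, for $k\ge3$, neither side of \eqref{known} is the truth. Writing
\[
 \Phi(N)=\frac{N}{(\log N)^\delta(\log\log N)^{\gamma}},\qquad \gamma=\frac32-\frac{\log\log2}{2\log2},
\]
we prove, in Theorem \ref{main} below, that
\begin{equation}\label{result}
 B_k(N)\asymp_k\Phi(N)\qquad\text{for every fixed }k\ge3.
\end{equation}

\begin{example}\label{coloring}
Let $\Omega(a)$ count the prime factors of $a$ with multiplicity, let $\lg$ denote the logarithm to base $2$, and put
\[
 \kappa(K)=K+\tfrac12\lg K .
\]
Take $K=\lfloor\lg\log N\rfloor$. Color $a$ green if $a>\sqrt N$. Otherwise, color $a$ red if $2\Omega(a)\le\kappa(K)$ and blue if $2\Omega(a)>\kappa(K)$. This coloring attains \eqref{result}. Its essential property is that a monochromatic factorization $n=ab\le N$ satisfies
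\begin{equation}\label{balanced}
 a,b\le\sqrt N\qquad\text{and}\qquad|\Omega(a)-\Omega(b)|\le|\Omega(n)-\kappa(K)| .
\end{equation}
Here is a heuristic explanation of $\gamma$. An integer with $K$ prime factors has $2^K\asymp\log N$ divisors, which is just enough for one of them to fall near $\sqrt N$. Only a proportion of about $K^{-1/2}$ of its factorizations split the prime factors evenly. To compensate, about $\frac12\lg K$ extra prime factors are needed, and each of them multiplies the number of available integers by about $\log2$. Finally, $(\log2)^{\frac12\lg K}=K^{3/2-\gamma}$.
\end{example}

The main task is to show that no finite coloring does better. Ford's work shows that the prime factors of a typical entry $ab$ of the table obey a ballot condition: for every $y$, not too many of them lie below $y$. Imposing such a condition on $a$ and on $b$ separately, as in \cite{FordExtremal}, makes the two factors independent, but it loses a power of $\log\log N$. We must therefore impose it only on the product. This makes $a$ and $b$ negatively correlated on an unbounded number of scales, and a coloring might try to exploit each of these scales. We show in Lemma \ref{ramsey} that it cannot gain more than a constant: however the space of paths is colored with $k$ colors, two Brownian motions conditioned to have a positive sum receive the same color with probability at least $c_k>0$.

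Our arithmetic framework, including the blocks of primes, the reduction in Lemma \ref{upper}, and the count of close divisors, is adapted from Ford \cite{FordShort}. Conditioned Poisson walks are also central to the work of Green and Sawhney \cite{GS}, who announce an asymptotic formula for the multiplication table. The closest relatives of Lemma \ref{ramsey} known to us concern independent and sparse sets in powers of a fixed graph, and are due to Dinur, Friedgut, and Regev \cite{DFR} and to Friedgut and Regev \cite{FR}. These results require a product structure and a finite alphabet, neither of which is available here. We use instead the resampling of Brownian bridges, in the manner of Corwin and Hammond \cite{CH}, together with the hypercontractive argument behind Friedgut's junta theorem \cite{Friedgut}.

\section{Main construction}

Lemmas \ref{ballot}--\ref{upper} give the upper bound in \eqref{result}. Lemmas \ref{levelone}--\ref{ramsey} concern Brownian paths only. Lemma \ref{transfer} converts paths into patterns of prime factors, and the lower bound then follows.

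We first record some standard facts. Let $P^+(n)$ be the largest prime factor of $n$, with $P^+(1)=1$. The definitions of $\delta$ and $\gamma$ amount to
\begin{equation}\label{exponents}
 2e\log2=2^{2-\delta},\qquad(\log2)^{\frac12\lg H}=H^{3/2-\gamma}.
\end{equation}
As in \cite[\S2]{FordShort}, put $\lambda_0=1.9$, and let $\lambda_j$ be the largest prime such that $s_j=\sum_{\lambda_{j-1}<p\le\lambda_j}1/p$ is at most $\log2$. Let $\mathcal P_j$ be the set of primes in $(\lambda_{j-1},\lambda_j]$. By the prime number theorem,
\begin{equation}\label{blocks}
 \log\lambda_j\asymp2^j,\qquad s_j\ge\log2-\frac1{\lambda_j},\qquad
 \sum_{\substack{p\in\mathcal P_j\\x\le\log p\le x+y}}\frac1p\ll\frac{y}{2^{j}}\quad(y\ge1).
\end{equation}
By the sieve, if $x\ge p$, then $O(x/\log p)$ integers up to $x$ have no prime factor below $p$.

Let $b_1,b_2,\ldots$ be independent Poisson variables of mean $1$, and put $S_n=b_1+\cdots+b_n-n$. We use the classical estimates
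\begin{equation}\label{walk}
 \PP(S_n=s)\ll\frac1{\sqrt{n+1}},\qquad
 \PP\Big(\max_{i\le n}(\pm S_i)\le y\Big)\ll\frac{y+1}{\sqrt{n+1}}\quad(y\ge0),
\end{equation}
valid for either fixed sign; see \cite[Chapters 2 and 5]{LL}. The next lemma is of a familiar type, and we include its short proof.

\begin{lemma}\label{ballot}
Let $n\ge0$, $y\ge1$, and $s\in\mathbb Z$. The probability that $S_n=s$ and that
\[
 S_i\le y+\lg(i+1),\qquad S_{n-i}-S_n\le y\qquad(0\le i\le n)
\]
is $O(y^3(n+1)^{-3/2})$.
\end{lemma}

\begin{proof}
Applying \eqref{walk} to the first third, the reversed last third, and the middle third of the first $m$ steps gives
\[
 \PP\Big(\max_{i\le m}S_i=S_m=t\Big)\ll(t+1)(m+1)^{-3/2}\qquad(t\ge0).
\]
Summing over the position $m$ and the value $t$ of the maximum, we obtain
\[
 \PP\big(S_i\le y+\lg(i+1)\text{ for }i\le n\big)
 \ll\sum_{m=0}^n\frac{(y+\lg(m+1))^2}{(m+1)^{3/2}(n-m+1)^{1/2}}\ll\frac{y^2}{\sqrt{n+1}}.
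\]
Now apply this bound to the first third of the $n$ steps, and apply \eqref{walk} to the other two thirds as before.
\end{proof}

For integers $m,H\ge1$ and real $z\ge1$, let $L_{H,z}(m)$ be the number of distinct values of $\lfloor\log d\rfloor$ as $d$ runs over the divisors of $m$ such that
\begin{equation}\label{admissible}
 |2\Omega(d)-\Omega(m)|\le|\Omega(m)-\kappa(H)|+z.
\end{equation}

\begin{lemma}\label{sumL}
Uniformly in $H$ and $z$,
\[
 \sum_{P^+(m)\le\lambda_H}\frac{L_{H,z}(m)}{m}\big(1+2^{-H}\log m\big)^3\ll z\,2^{(2-\delta)H}H^{-\gamma}.
\]
\end{lemma}

\begin{proof}
Write $m=m_1m_2$, with $m_1$ squarefree and $m_2$ a square. Then $L_{H,z}(m)\le2\tau(m_2)L_{H,z+2\Omega(m_2)}(m_1)$, where $\tau$ is the divisor function. The sum of $\tau(m_2)(1+\log m_2)^4/m_2$ over squares converges, so it suffices to treat squarefree $m$.

Suppose that $m$ has $b_j$ prime factors in $\mathcal P_j$. For $0\le j\le H$, put
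\begin{gather*}
 \omega_j=b_1+\cdots+b_j,\qquad Y_j=1+\sum_{i\le j}2^{i-j}b_i,\\
 \theta_j=\min\{\lg(j+1),\tfrac12\lg H\},\qquad T_j=\omega_j-j-\theta_j.
\end{gather*}
Thus $T_0=0$, $T_H=\Omega(m)-\kappa(H)$, and $1+2^{-H}\log m\ll Y_H$.

Fix $j$, and write a divisor satisfying \eqref{admissible} as $d=d'd''$, where $d'$ collects its primes up to $\lambda_j$. For a given $d''$, there are $O(2^jY_j)$ possible values of $\lfloor\log d\rfloor$. Also,
\[
 |2\Omega(d'')-(\omega_H-\omega_j)|\le R:=|T_H|+z+\omega_j.
\]
Hence there are $O(2^{\omega_H-\omega_j}\min\{1,R/\sqrt H\})$ choices of $d''$. Indeed, this follows from the size of the central binomial coefficient if $\omega_H-\omega_j\ge H/2$, and otherwise $R\ge H/2$ and the bound is trivial. We have $R\ll z(j+1)(1+|T_j|+|T_H|)$ and $\min\{1,(j+1)/\sqrt H\}=2^{\theta_j-\theta_H}$. Therefore
\[
 L_{H,z}(m)\ll zY_j(1+|T_j|+|T_H|)\,2^{H+T_H-T_j}.
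\]
We use this with $j=J$, the first index at which $T_j$ is largest.

The sum of $1/m$ over the squarefree $m$ with a given vector $\mathbf b=(b_j)$ is at most
\[
 \prod_{j\le H}\frac{(\log2)^{b_j}}{b_j!}=e^H(\log2)^{\kappa(H)+T_H}\prod_{j\le H}\frac{e^{-1}}{b_j!}.
\]
By \eqref{exponents}, it remains to show that, for independent Poisson variables $b_j$ of mean $1$,
\begin{equation}\label{poisson}
 \E\Big[Y_JY_H^3(1+|T_J|+|T_H|)(\log2)^{T_J}(2\log2)^{T_H-T_J}\Big]\ll H^{-3/2}.
\end{equation}

For integers $u,v\ge0$, let $E$ be the event that $J=j$, $\lfloor T_j\rfloor=u$, and $\lfloor T_j-T_H\rfloor=v$. The polynomial $Y_jY_H^3$ is a nonnegative combination, with bounded total weight, of products of falling factorials of the $b_i$ of total degree at most $4$. Repeated use of the identity $\E[b_if(\mathbf b)]=\E f(\mathbf b+\mathbf e_i)$ therefore gives $\E[Y_jY_H^3\one_E]\ll\PP(E')$, where $E'$ is the event that
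\[
 \max_iT_i\le u+1,\qquad T_j\ge u-4,\qquad|T_H-u+v|\le5.
\]
On $E'$, there are $O(1)$ possibilities for $S_j$ and $S_H$. Since $0\le\theta_{j+i}-\theta_j\le\lg(i+1)$, Lemma \ref{ballot} applies with $y=u+v+6$ both to the first $j$ steps and to the last $H-j$ steps. So
\[
 \PP(E')\ll(u+v+6)^6(j+1)^{-3/2}(H-j+1)^{-3/2}.
\]
As $\log2<1<2\log2$, summation over $j$, $u$, and $v$ proves \eqref{poisson}.
\end{proof}

\begin{lemma}\label{upper}
The coloring in Example \ref{coloring} has $O(\Phi(N))$ monochromatic products up to $N$.
\end{lemma}

\begin{proof}
We may assume that $N$ is large, and we may discard the products up to $N/\log N$. Let $n=ab$ satisfy \eqref{balanced}, with $2^{-r-1}N<n\le2^{-r}N$. Both factors then exceed $N^{1/3}$ and lie in $(2^{-r-1}\sqrt N,\sqrt N]$. Assume that $p=P^+(a)\le P^+(b)$, and let $s$ be the largest divisor of $b$ having no prime factor below $p$. Write $n=mps$ and $a=pd$. Then $s\ge p$, $P^+(m)\le p$, and $d\mid m$.

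Let $p\in\mathcal P_H$, so that $H\le K+O(1)$. By \eqref{balanced},
\[
 |2\Omega(d)-\Omega(m)|\le|\Omega(m)-\kappa(H)|+|\kappa(K)-\kappa(H)|+2\Omega(ps).
\]
Since $\Omega(ps)\le\log N/\log p$, condition \eqref{admissible} holds with $z=z_H=C2^{K-H}\ge1$, where $C$ is a suitable absolute constant. Moreover, $mp\ge a>N^{1/3}$ implies that $z_H\ll1+2^{-H}\log m$.

Given $r$, $m$, and $p$, the sieve leaves $O(2^{-r-H}N/(mp))$ choices of $s$. Each value of $\lfloor\log d\rfloor$ confines $\log p$ to an interval of length $O(r+1)$. By \eqref{blocks}, the sum of $1/p$ for given $r$, $H$, and $m$ is thus $O((r+1)2^{-H}L_{H,z_H}(m))$. Summing over $r$ and using Lemma \ref{sumL}, we find that the number of $n$ is
\begin{multline*}
 \ll N\sum_{H\le K+O(1)}4^{-H}\sum_{P^+(m)\le\lambda_H}\frac{L_{H,z_H}(m)}{m}\Big(\frac{1+2^{-H}\log m}{z_H}\Big)^3\\
 \ll N\sum_{H\le K+O(1)}4^{H-K}2^{-\delta H}H^{-\gamma}\ll\Phi(N),
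\end{multline*}
as required.
\end{proof}

We now turn to Brownian paths. Let $\xi=(X,D)$ be a standard Brownian motion in $\mathbb R^3\times\mathbb R$ started at the origin, and define
\[
 U=\frac{|X|+D}{\sqrt2},\qquad V=\frac{|X|-D}{\sqrt2}.
\]
A \emph{window} is a compact interval $\T=[t_0,t_1]\subset(0,\infty)$, and a Borel set of paths is \emph{local} if membership in it depends only on the restriction to some window. Given $\T$, let $\W$ be the law of a real standard Brownian motion restricted to $\T$. The process $|X|$ is the Doob transform, by the function $x\mapsto x$, of Brownian motion killed at $0$ \cite[Chapter VI, \S3]{RY}. Consequently, the restriction of $(U,V)$ to $\T$ has the law
\begin{equation}\label{density}
 \pi(du,dv)=w(u+v)\,\W(du)\,\W(dv),\qquad
 w(z)=\frac{z(t_0)z(t_1)}{t_0}\,\one\{z>0\text{ on }\T\}.
\end{equation}
The weight $w$ is log-concave, and it is nondecreasing for the pointwise order on paths.

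The \emph{bridge} of a path on an interval $I$ is the path minus its chord on $I$. The words ``outside $I$'' will always include the endpoints of $I$. We use the following standard results, the first two of which pass from finite dimensions to paths by discretization.

\begin{enumerate}[label=(G\arabic*)]
\item Increasing events for a Brownian bridge are positively correlated \cite{Pitt}. By \eqref{density}, given $V$ and given $U$ outside $I$, the bridge of $U$ on $I$ is a Brownian bridge conditioned on an increasing event. It therefore lies in any increasing set with at least the probability that a Brownian bridge does. The same holds with $U$ and $V$ exchanged.
\item If $f(u,s)$ is log-concave, then so is $s\mapsto\int f(u,s)\,\W(du)$ \cite{Prekopa}.
\item Call $f\ge0$ totally positive if $f(x,y)f(x',y')\ge f(x,y')f(x',y)$ for $x\le x'$ and $y\le y'$. If a density on $\mathbb R^n$ is a product of totally positive functions of pairs of coordinates, then the conditional law of one coordinate given another is stochastically increasing in the latter \cite{KR}. The function $\rho(x-y)$ is totally positive whenever $\rho$ is log-concave.
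\item If $\varphi$ is continuous, piecewise linear, and eventually constant, with $\varphi(0)=0$ and with its corners in $\T$, then the image of $\W$ under $v\mapsto v+\varphi$ has density $\exp(\langle\varphi,v\rangle-\frac12\langle\varphi,\varphi\rangle)$, where $\langle\varphi,v\rangle=\int\varphi'\,dv$. This is the Cameron--Martin formula.
\item A contraction $Q$ of a Gaussian Hilbert space induces an operator $\Gamma(Q)$ that preserves the Wiener chaos of each degree $d$ and has norm at most $\|Q\|^d$ there, and $\Gamma(QQ')=\Gamma(Q)\Gamma(Q')$. An element $q$ of degree at most $d$ satisfies $\|q\|_4\le3^{d/2}\|q\|_2$. The maximal correlation between functions of two jointly Gaussian families equals that between linear functions of them. See \cite[Chapters 4, 5, and 10]{Janson}.
\end{enumerate}

For $i\in\mathbb Z$, define the nested intervals
\[
 I_i=[2^{i-1},2^{i+1}],\qquad I_i'=[2^{i-2},2^{i+2}],\qquad I_i''=[2^{i-3},2^{i+3}].
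\]
In the next two lemmas, $U$ and $V$ are restricted to a fixed window $\T$, the index $i$ satisfies $I_i''\subseteq\T$, and $A$ is a Borel set of paths on $\T$. No constant depends on $\T$, $i$, or $A$. We put
\begin{equation}\label{hg}
 h=h(V)=\PP(U\in A\mid V),\qquad g_i=g_i(U,V)=\PP\big(U\in A\mid V,\ U|_{I_i''}\big).
\end{equation}
By \eqref{density} and the Markov property, $g_i$ depends on $V$ only through its values outside $I_i''$. We interpret $0/0$ as $0$.

\begin{lemma}\label{levelone}
Almost surely,
\[
 \sum_i\E\bigg[\frac{(g_i-h)^2}{g_i+h}\,\bigg|\,V\bigg]\ll h\log\frac1h .
\]
\end{lemma}

\begin{proof}
We condition on $V=v$ throughout, and we may assume that $h>0$. Then $U$ is a Markov process. We first show that, for $t<t'$ in $\T$, the maximal correlation between $U(t)$ and $U(t')$ is at most $\sqrt{t/t'}$.

Impose the condition $U>-v$ only on a finite grid of times containing $t$, $t'$, and $t_1$. Given $U(t)=x$, the later grid values $y_l$ form a Gaussian random walk from $x$, reweighted by a product $\prod_l\rho_l(y_l)$ of log-concave functions. Apply (G3) once in the variables $x,y_l$ and once in the variables $-x,y_l-x$. This shows that $U(t')$ is stochastically increasing in $x$ and that $U(t')-x$ is stochastically decreasing in $x$. Both properties persist as the grid is refined. So the quantiles of $U(t')$ are $1$-Lipschitz in $x$, and the operator
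\[
 Pf(x)=\E[f(U(t'))\mid U(t)=x]
\]
does not increase Lipschitz constants. The time inversion $u(s)\mapsto su(1/s)$ preserves Brownian motion and the form of the reweighting. The same argument therefore shows that the adjoint $P^*$ multiplies Lipschitz constants by at most $t/t'$. Hence $\|(P^*P)^nf\|_2=O_f((t/t')^n)$ for every Lipschitz $f$ of mean zero. Such functions are dense among those of mean zero, so the spectral theorem proves the claim.

Now restrict $i$ to one residue class modulo $10$. The pieces $U|_{I_i''}$ form a Markov chain whose transition operators have norm at most $\frac14$ on functions of mean zero. We claim that, if $a_i$ is a function of $U|_{I_i''}$ with mean zero and $|a_i|\le1$, then
\begin{equation}\label{product}
 \E\prod_i(1+a_i)\le\exp\Big(\frac12\sum_i\|a_i\|_2^2\Big).
\end{equation}
We use the operator method for large deviations of Markov chains (compare \cite{LP}). Let $Q$ fix constants and halve functions of mean zero. Each transition operator has the form $Q\widetilde PQ$ with $\|\widetilde P\|\le1$. So the left side of \eqref{product} is at most the product of the norms of the positive operators $Q(1+a_i)Q$. For a constant $c$ and a function $f$ of mean zero,
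\begin{align*}
 \E(1+a_i)(c+f/2)^2&\le c^2+|c|\,\|a_i\|_2\|f\|_2+\tfrac12\|f\|_2^2\\
 &\le\big(1+\tfrac12\|a_i\|_2^2\big)\big(c^2+\|f\|_2^2\big),
\end{align*}
and \eqref{product} follows.

Let $\E_A$ denote expectation conditioned further on $U\in A$. On functions of $U|_{I_i''}$, it has density $r_i=g_i/h$. Put
\[
 f_i=\frac{r_i-1}{r_i+1},\qquad a_i=\frac{f_i-\E f_i}4,\qquad\tau_i=\E\frac{(r_i-1)^2}{r_i+1}=\E(r_i+1)f_i^2 .
\]
Then $|a_i|\le\frac12$, $\E_Aa_i=\tau_i/4$, $\E a_i^2\le\tau_i/16$, and $\E_Aa_i^2\le\tau_i/8$. Using $\log(1+a)\ge a-a^2$, Jensen's inequality, and \eqref{product}, we obtain
\[
 \frac18\sum_i\tau_i\le\log\E_A\prod_i(1+a_i)\le\log\frac1h+\frac1{32}\sum_i\tau_i .
\]
The $i$th term in the lemma is $h\tau_i$, so summing over the ten residue classes completes the proof.
\end{proof}

For $0<\sigma\le\infty$, let $\xi^{i,\sigma}$ be obtained from $\xi$ by replacing its bridge $\beta$ on $I_i$ with $e^{-\sigma}\beta+\sqrt{1-e^{-2\sigma}}\,\beta'$, where $\beta'$ is an independent copy of $\beta$. For any function $F$ of $\xi$, write $F^{i,\sigma}=F(\xi^{i,\sigma})$ and $F^{(i)}=F^{i,\infty}$.

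\begin{lemma}\label{local}
The functions in \eqref{hg} have the following properties.
\begin{enumerate}[label=(\alph*)]
\item For every continuous pseudometric $\varrho$ on $[0,1]$,
\[
 \E\,\varrho\big(h(V),h(V^{(i)})\big)^2\ll\E\,\varrho(h,g_i)^2,
\]
with an absolute implied constant.
\item There is a universal function $\eta$, with $\eta(\sigma)\to0$ as $\sigma\to0$, such that
\[
 \E\big(h(V)-h(V^{i,\sigma})\big)^2\le\eta(\sigma)\,\E(h-g_i)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Brownian scaling, we may take $i=0$, and we drop this index. Call a random pair of paths \emph{dominated} if its law is at most an absolute constant times $\pi$. We shall erase the values of $V$ inside $I'$ by passing through four dominated pairs.

For each endpoint $t$ of $I'$, let $e_t$ be the tent function supported on $I''$ with peak $e_t(t)=1$. Let $u^\circ$ be the bridge of $u$ on $I''$, and put
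\[
 u^+=u+\sum_{t\in\partial I'}e_t\,\one\{u^\circ(t)<1\}.
\]
This map is a translation on each of four sets. The quantity $\langle e_t,u^+\rangle$ is a fixed positive multiple of $(u^+)^\circ(t)$, and $(u^+)^\circ(t)<3$ whenever $e_t$ is added. By (G4), the image of $\W$ is at most a constant times $\W$. Since $w$ is nondecreasing, the pairs $(U^+,V)$ and $(U^+,V^+)$ are dominated. Furthermore,
\begin{equation}\label{gap}
 U^+(t)+V^+(t)\ge1\qquad(t\in\partial I').
\end{equation}
This is clear if $e_t$ was added to either path. Otherwise, $U^\circ(t)$ and $V^\circ(t)$ are at least $1$, and the chord of $U+V$ on $I''$ is positive.

Call a bridge on $I'$ \emph{high} if it stays above $-\frac12$, and let $c_0>0$ be the probability that a Brownian bridge is high. Obtain $U^*$ from $U^+$ by resampling its bridge on $I'$ from the conditional law under $\pi$, given $V^+$ and the rest of $U^+$, conditioned further on being high. By (G1), this last conditioning has probability at least $c_0$, so $(U^*,V^+)$ is dominated. Obtain $V^*$ from $V^+$ by replacing its bridge on $I'$ with an independent Brownian bridge conditioned on being high. By \eqref{gap}, every high bridge gives $U^*+V^*>0$ on $I'$. The law of the new bridge is therefore at most $c_0^{-1}$ times the conditional law under $\pi$, and $(U^*,V^*)$ is dominated.

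The paths $V$, $V^+$, and $V^*$ agree outside $I''$. So each two consecutive terms of
\[
 h(V),\quad g(U^+,V),\quad h(V^+),\quad g(U^*,V),\quad h(V^*)
\]
are the values of $h$ and $g$ at a dominated pair. The triangle inequality gives
\begin{equation}\label{erase}
 \E\,\varrho\big(h(V),h(V^*)\big)^2\ll\E\,\varrho(h,g)^2 .
\end{equation}
The path $V^*$ is determined by the independent high bridge and by $V$ outside $I'$. Thus $V$ and $V^{(0)}$ lead to the same $V^*$, and (a) follows.

For (b), put
\[
 G=g-\E[h(V^*)\mid V],\qquad\overline G(V)=\E[G\mid V].
\]
Then $G$ depends on $V$ only outside $I'$, and $\|G\|_2\ll\|h-g\|_2$ by \eqref{erase}. Also, $h(V)-h(V^{0,\sigma})=\overline G(V)-\overline G(V^{0,\sigma})$. Fix $\varepsilon>0$. We shall approximate $\overline G$ by a function with a uniform modulus of continuity.

Choose $M$ so that a Brownian bridge on $I'$ stays above $-M$ with probability at least $1-\varepsilon$. Let $\chi(v)$ be $1$ if the minimum of the bridge of $v$ on $I'$ is at least $-M$, let it be $0$ if this minimum is at most $-M-1$, and interpolate linearly. Jensen's inequality, followed by (G1) given $U$ and given $V$ outside $I'$, yields
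\begin{equation}\label{cutoff}
 \|(1-\chi)\overline G\|_2^2\le\E\big[G^2\,\one\{\chi(V)<1\}\big]\le\varepsilon\|G\|_2^2 .
\end{equation}

Let $Y$ be the part of $V$ outside $I$. Let $\nu_Y$ be the probability measure obtained by reweighting $\W(du)$ by $w(u+V)$, with the positivity condition omitted in the interior of $I$. The law of $U$ given $V=v$ is $p_v\nu_Y$, where
\[
 p_v(u)=\frac{\one\{u+v>0\text{ on }I\}}{z_v(0)},\qquad z_v(s)=\nu_Y\{u:u+v>s\text{ on }I\}.
\]
Suppose that $\chi(v)>0$. Under $\nu_Y$, and given $u$ outside $I'$, the bridge of $u$ on $I'$ is a Brownian bridge conditioned on an increasing event. By (G1), it exceeds $M+2$ throughout $I$ with probability at least some $c_1=c_1(\varepsilon)>0$. Hence $z_v(1)\ge c_1$. Since $z_v$ is log-concave by (G2), and $z_v(0)\le1$, we obtain
\begin{equation}\label{nearwall}
 \PP\Big(\min_I(U+V)\le s\,\Big|\,V=v\Big)=1-\frac{z_v(s)}{z_v(0)}\le1-c_1^s\qquad(0\le s\le1).
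\end{equation}
It follows that, on paths with a given $Y$, the map $v\mapsto\chi(v)p_v\in L^2(\nu_Y)$ is bounded and uniformly continuous for the supremum norm. The bound and the modulus of continuity depend only on $\varepsilon$.

Let $a_Y(u)$ be the probability that $u+v>0$ on $I$ when $v$ is obtained by completing $Y$ with a Brownian bridge. The law of $U$ given $Y$ is proportional to $a_Y\nu_Y$, and so it is at least $a_Y\nu_Y$. We claim that there is $c_2=c_2(\varepsilon)>0$ such that
\begin{equation}\label{accept}
 \PP\big(a_Y(U)<c_2\mid V=v\big)\le2\varepsilon\qquad\text{whenever }\chi(v)>0.
\end{equation}
Write $\psi_0(t)=\operatorname{dist}(t,\partial I)^{1/3}$. By \eqref{nearwall} and (G1), there are $s,M'>0$ depending only on $\varepsilon$ such that, with conditional probability at least $1-2\varepsilon$, the sum $U+v$ exceeds $s$ at both ends of $I$ and the bridge of $U$ on $I$ is at least $-M'\psi_0$. In that case, $a_Y(U)$ is at least the probability that a Brownian bridge on $I$ stays above $M'\psi_0-s$, which is positive. This proves \eqref{accept}.

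Now put $G_0=G\,\one\{a_Y(U)\ge c_2\}$ and $\overline G_0(v)=\int G_0\,\chi(v)p_v\,d\nu_Y$. By \eqref{cutoff}, \eqref{accept}, and the Cauchy--Schwarz inequality,
\[
 \|\overline G-\overline G_0\|_2\le3\sqrt\varepsilon\,\|G\|_2 .
\]
Also, $\E\int G_0^2\,d\nu_Y\le c_2^{-1}\|G\|_2^2$. The paths $V$ and $V^{0,\sigma}$ have the same $Y$, and their distance is at most $\sup|\xi-\xi^{0,\sigma}|$. This supremum is independent of $Y$ and tends to $0$ in probability as $\sigma\to0$. The uniform continuity above and the Cauchy--Schwarz inequality in $L^2(\nu_Y)$ therefore give
\[
 \|\overline G_0(V)-\overline G_0(V^{0,\sigma})\|_2\le\sqrt\varepsilon\,\|G\|_2
\]
once $\sigma$ is small in terms of $\varepsilon$ alone. For such $\sigma$, we conclude that $\|h(V)-h(V^{0,\sigma})\|_2\le7\sqrt\varepsilon\,\|G\|_2$, which proves (b).
\end{proof}

The next lemma says that boundedly many scales essentially decide whether the conditional probability of $U\in A$ is extremely small. For a finite set $J\subset\mathbb Z$, let $\Z_J$ be the $\sigma$-algebra generated by $\xi$ on $\bigcup_{j\in J}I_j$.

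\begin{lemma}\label{junta}
Let $A$ be a local set, let $\Lambda\ge1$, and let $h_\infty=\PP(U\in A\mid V)$, where we now condition on the whole path $V$. Put
\[
 \psi(x)=\max\Big\{0,1+\frac{\log x}{\Lambda}\Big\},\qquad F=\psi(h_\infty).
\]
There is a set $J\subset\mathbb Z$, of size bounded in terms of $\Lambda$ alone, such that $\E\Var(F\mid\Z_J)\ll\Lambda^{-1/2}$, with an absolute implied constant.
\end{lemma}

\begin{proof}
The pseudometric $\varrho(x,y)=\min\{1,\Lambda|\psi(x)-\psi(y)|\}$ is $O(|x-y|/(x+y))$, and it vanishes unless $x+y\ge e^{-\Lambda}$. So
\[
 \varrho(h,g_i)^2\ll\frac1{\max\{h,e^{-\Lambda}\}}\cdot\frac{(g_i-h)^2}{g_i+h},\qquad
 (h-g_i)^2\le2\,\frac{(g_i-h)^2}{g_i+h}.
\]
Apply Lemmas \ref{levelone} and \ref{local}, and let the window increase to $(0,\infty)$. Then $h\to h_\infty$ almost surely, by martingale convergence. Fatou's lemma gives
\begin{align}
 \sum_{i\in\mathbb Z}\E\min\{1,\Lambda|F-F^{(i)}|\}^2&\ll\Lambda,\label{energy}\\
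 \sum_{i\in\mathbb Z}\E(F-F^{i,\sigma})^2&\ll e^{2\Lambda}\eta(\sigma).\label{stable}
\end{align}

We need one Gaussian observation. In each coordinate, the variables $x_j=2^{-j/2}\xi(2^j)$ form a stationary Gaussian Markov chain, whose covariance operator on $\ell^2(\mathbb Z)$ is bounded and invertible. The conditional mean of $x_j$ given all the others is $\frac{\sqrt2}3(x_{j-1}+x_{j+1})$. So projecting from the span of the even terms to that of the odd terms and back has spectral radius at most $\rho_0^2$, where $\rho_0=2\sqrt2/3<1$. By (G5),
\begin{equation}\label{angle}
 (x_j)_{j\text{ even}}\text{ and }(x_j)_{j\text{ odd}}\text{ have maximal correlation at most }\rho_0.
\end{equation}
The same argument proves \eqref{angle} conditionally on any $\Z_J$, since this conditioning merely fixes some of the $x_j$.

The bridges of $\xi$ on the intervals $I_i$ with $i$ even are independent, and the orthogonal complement of their span is spanned by the $x_j$ with $j$ odd. The same is true with the parities exchanged. Let $P_0$ and $P_1$ be the projections onto the spans of the even and of the odd bridges. By \eqref{angle}, we have $P_0+P_1\ge1-\rho_0$, and hence $\|e^{-\sigma P_0}e^{-\sigma P_1}\|<1$ for each $\sigma>0$. The operator $\Gamma(e^{-\sigma P_0})$ is the product, over even $i$, of the commuting positive contractions $F\mapsto\E[F^{i,\sigma}\mid\xi]$. Therefore
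\[
 \|F-\Gamma(e^{-\sigma P_0})F\|_2^2\le\langle F,F-\Gamma(e^{-\sigma P_0})F\rangle\le\frac12\sum_{i\text{ even}}\E(F-F^{i,\sigma})^2,
\]
and likewise for $P_1$. By \eqref{stable}, we may choose $\sigma=\sigma(\Lambda)$ so that $F$ is within $1/(2\Lambda)$ of $\Gamma(e^{-\sigma P_0}e^{-\sigma P_1})F$ in $L^2$. By (G5), there is then $d=d(\Lambda)$ such that the projection $f$ of $F$ onto degrees at most $d$ satisfies $\|F-f\|_2\le1/\Lambda$.

Let $E_i$ be conditional expectation given $\xi$ outside $I_i$, and let $\Delta_i=1-E_i$. For a small $\tau=\tau(\Lambda)>0$, put
\[
 J=\{i:\|\Delta_iF\|_2^2>\tau\}.
\]
Since $0\le F\le1$, it follows from \eqref{energy} that $|J|\ll\Lambda/\tau$. Fix a parity, and let $i$ run over the integers of that parity outside $J$. The corresponding projections $E_i$ commute and preserve each chaos. Put $\Pi=\prod_iE_i$. The operator $\sum_i\Delta_i$ has its spectrum in the nonnegative integers, and its kernel is the range of $\Pi$. So we may define
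\[
 q=\Big(\sum_i\Delta_i\Big)^{-1}(1-\Pi)f .
\]
This function has degree at most $d$, and it satisfies $\sum_i\|\Delta_iq\|_2^2\le1$ and $\|\Delta_iq\|_2^2\le\|\Delta_iF\|_2^2\le\tau$. By (G5),
\[
 \sum_i\|q-q^{(i)}\|_2^2\le2,\qquad\sum_i\|q-q^{(i)}\|_4^4\le4\cdot9^d\tau .
\]
Moreover,
\[
 \|(1-\Pi)f\|_2^2=\sum_i\langle F,\Delta_iq\rangle=\frac12\sum_i\E\big[(F-F^{(i)})(q-q^{(i)})\big].
\]
By \eqref{energy} and the Cauchy--Schwarz inequality, the events $|F-F^{(i)}|\le1/\Lambda$ contribute $O(\Lambda^{-1/2})$. The complementary events have probabilities with sum $O(\Lambda)$, so by H\"older's inequality they contribute $O(\Lambda^{3/4}(9^d\tau)^{1/4})$. Taking $\tau=9^{-d}\Lambda^{-5}$, we obtain $\|F-\Pi F\|_2^2\ll\Lambda^{-1/2}$.

Let $F_0$ and $F_1$ be the functions $\Pi F$ for the two parities. Given $\Z_J$, one is a function of the odd $x_j$ and the other is a function of the even $x_j$. The conditional form of \eqref{angle} gives
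\[
 (1-\rho_0)\,\E\Var(F_0\mid\Z_J)\le\|F_0-F_1\|_2^2\ll\Lambda^{-1/2},
\]
and the lemma follows.
\end{proof}

We can now prove the Ramsey theorem for paths. It has no density version, since $U$ and $V$ never both lie in the set $\{u:u(1)<0\}$, which has positive probability. The proof removes one color at a time by pushing both paths upward.

\begin{lemma}\label{ramsey}
For each $k\ge0$, there are $\varepsilon_k,c_k>0$ with the following property. If $A_1,\ldots,A_k$ are local sets with $\PP(V\in A_1\cup\cdots\cup A_k)\ge1-\varepsilon_k$, then
\[
 \PP(U\in A_i,\ V\in A_i)\ge c_k\qquad\text{for some }i.
\]
\end{lemma}

\begin{proof}
The case $k=0$ is vacuous, with $\varepsilon_0=\frac12$. Let $k\ge1$, and put $\varepsilon=\varepsilon_{k-1}/12$ and $\alpha=1/(2k)$. We shall take $\varepsilon_k\le\frac12$, so we may assume that $A=A_k$ satisfies $\PP(U\in A)\ge\alpha$. All constants below depend only on $\alpha$ and $\varepsilon$.

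Apply Lemma \ref{junta} to $A$, with a large $\Lambda\ge2\log(2/\alpha)$. Then $\PP(F\ge\frac12)\ge\PP(h_\infty\ge\alpha/2)\ge\alpha/2$. Since
\[
 \Var(F\mid\Z_J)\ge\tfrac14\,\PP(F=0\mid\Z_J)\,\PP(F\ge\tfrac12\mid\Z_J),
\]
the event $E=\{\PP(F=0\mid\Z_J)\le\varepsilon\}$ has probability at least $\alpha/4$ if $\Lambda$ is large enough.

Let $\widehat\xi$ have the law of $\xi$ conditioned on $E$, and let $\widehat V$ be the corresponding path. As $E\in\Z_J$, we can couple $\xi$ and $\widehat\xi$ so that they have the same bridges on the bounded components of $(0,\infty)\setminus\bigcup_{j\in J}I_j$ and the same increments on the unbounded component. Put
\[
 \varphi(t)=M\sum_{j\in J}2^{-j/2}\min\{t,2^j\}.
\]
If the constant $M$ is large, then $|\xi-\widehat\xi|\le\varphi$ on $\bigcup_{j\in J}I_j$ with probability at least $1-\varepsilon$. Since $\varphi$ is concave and nondecreasing, this inequality then holds everywhere, and it implies that $|V-\widehat V|\le\varphi$. Note that $\langle\varphi,V\rangle=M\sum_{j\in J}2^{-j/2}V(2^j)$ has bounded exponential moments of each fixed order, and that $\langle\varphi,\varphi\rangle$ is bounded.

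Let $B$ be any local set, and work on a sufficiently large window. The functions
\[
 \rho(v)=\int w(u+v)\,\W(du),\qquad\rho_A(v)=\int_Aw(u+v)\,\W(du)=h(v)\rho(v)
\]
are nondecreasing, and $\rho$ is the density of $V$. By the definition of $E$ and martingale convergence, $h(\widehat V)\ge\frac12e^{-\Lambda}$ with probability at least $1-2\varepsilon$. By (G4),
\[
 \E\frac{\rho(\widehat V+\varphi)}{\rho(\widehat V)}\le\frac4\alpha\int\rho(v+\varphi)\,\W(dv)\le\frac4\alpha\,\E e^{\langle\varphi,V\rangle}\ll1 .
\]
Markov's inequality now shows that, with probability at least $1-5\varepsilon$, we have both $\langle\varphi,V\rangle=O(1)$ and
\[
 \rho_A(V+\varphi)\ge\rho_A(\widehat V)\gg\rho(\widehat V)\gg\rho(\widehat V+\varphi)\ge\rho(V).
\]
Another application of (G4) gives, for a constant $c>0$,
\begin{align}
\begin{split}
 \PP(U\in A,\ V\in B)
 &=\int\one_B(v+\varphi)\rho_A(v+\varphi)e^{-\langle\varphi,v\rangle-\langle\varphi,\varphi\rangle/2}\,\W(dv)\\
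 &\ge c\,\big(\PP(V+\varphi\in B)-5\varepsilon\big).
\end{split}\label{push}
\end{align}
Also, for local sets $B$ and $B'$, the monotonicity of $w$, (G4), and the Cauchy--Schwarz inequality give
\begin{align}
\begin{split}
 \PP(U+\varphi\in B,\ V+\varphi\in B')&\le\E\big[\one_B(U)\one_{B'}(V)e^{\langle\varphi,U+V\rangle}\big]\\
 &\le C\,\PP(U\in B,\ V\in B')^{1/2}
\end{split}\label{shift}
\end{align}
for a constant $C$. Choose $\varepsilon_k\le\frac12$ with $C\sqrt{\varepsilon_k}\le6\varepsilon$.

\medskip
\noindent\textbf{Case 1.} Suppose that $\PP(V+\varphi\in A_k)\ge6\varepsilon$. Then \eqref{push} gives $\PP(U\in A_k,\ V\in A_k)\ge c\varepsilon$.

\medskip
\noindent\textbf{Case 2.} Suppose that $\PP(V+\varphi\in A_k)<6\varepsilon$. By \eqref{shift}, the path $V+\varphi$ lies outside $A_1\cup\cdots\cup A_k$ with probability at most $6\varepsilon$. So the local sets $A_i-\varphi$ with $i<k$ satisfy the hypothesis for $k-1$. By induction, for some $i<k$, both $U+\varphi$ and $V+\varphi$ lie in $A_i$ with probability at least $c_{k-1}$. Then \eqref{shift} gives $\PP(U\in A_i,\ V\in A_i)\ge(c_{k-1}/C)^2$.
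\end{proof}

To return to the integers, we discretize. Let $\mu_{K,\ell}$ be the multinomial law of the occupation numbers when $\ell$ balls are placed independently and uniformly in boxes $1,\ldots,K$.

\begin{lemma}\label{transfer}
For each $\varepsilon>0$, there is $C\ge1$ such that the following holds for all integers $K\ge C$ and $K/2\le\ell\le K$. There is a randomized rule that assigns to a path, using only its restriction to a window, a vector of $K$ nonnegative integers with sum $\ell$. If $\mathbf x$ and $\mathbf y$ are obtained from $U$ and $V$ by independent runs of the rule, then there is an event $\G$, of probability at least $1-\varepsilon$, such that:
\begin{enumerate}[label=(\alph*)]
\item on $\G$, we have $x_j+y_j\le C\min\{j,K+1-j\}$ for $1\le j\le K$;
\item on $\G$, the sums $\omega_j=\sum_{i\le j}(x_i+y_i)$ satisfy
\[
 \omega_j\le\frac{2\ell j}K+C-\min\{j,K-j\}^{1/3}\qquad(1\le j\le K);
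\]
\item for all vectors $\mathbf x'$ and $\mathbf y'$,
\[
 \PP(\G,\ \mathbf x=\mathbf x',\ \mathbf y=\mathbf y')\le CK\,\mu_{K,\ell}(\mathbf x')\,\mu_{K,\ell}(\mathbf y').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a path $u$, put
\[
 u^\flat(t)=\sqrt\ell\,\Big(1-\frac tK\Big)\,u\Big(\frac t{K-t}\Big)\quad(0<t<K),\qquad u^\flat(0)=u^\flat(K)=0.
\]
This turns Brownian motion into a Brownian bridge on $[0,K]$ with variance rate $\ell/K\in[\frac12,1]$. We have $U^\flat+V^\flat=\sqrt2\,|X^\flat|$, and the increments of $U^\flat$ and $V^\flat$ are no larger in absolute value than those of $\xi^\flat$.

Let $i_0$ be large in terms of $\varepsilon$. Take as \emph{nodes} the points $0$, $K$, $i^4$, and $K-i^4$, for integers $i$ with $i_0\le i\le(K/2)^{1/4}-1$. They divide $(0,K]$ into \emph{cells}. The two end cells have length $i_0^4$, and every other cell adjacent to a node of index $i$ has length $\asymp i^3$. The rule prescribes that, for each node $t$, the boxes up to $t$ contain exactly
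\[
 \lfloor\ell t/K-u^\flat(t)\rfloor
\]
balls, and it places the balls of each cell independently and uniformly in that cell. If some cell would receive a negative number of balls, the rule returns an arbitrary fixed vector. Only the window $[t_0,1/t_0]$ with $t_0=i_0^4/(K-i_0^4)$ is used.

Let $\G$ be the event that all of the following hold:
\begin{enumerate}[label=(\roman*)]
\item across each cell, of length $L$ say, the increment of $\xi^\flat$ has size at most $L^{0.51}$;
\item within each cell, the partial sums of $\mathbf x$ and of $\mathbf y$ differ from their linear interpolations by at most $L^{0.51}$;
\item $|X^\flat|\ge i^{1.6}$ at each node of index $i$;
\item $w(U+V)\le C'K$, where $w$ is the weight for the window $[t_0,1/t_0]$.
\end{enumerate}
Under (i), each cell receives between $L/4$ and $2L$ balls from each path. Gaussian tail bounds and Hoeffding's inequality show that (i) or (ii) fails with probability $O(\sum_{\text{cells}}L\exp(-cL^{0.02}))$, for an absolute $c>0$. At a node of index $i$, the three independent coordinates of $X^\flat$ have standard deviation $\asymp i^2$, so (iii) fails with probability $O(\sum_{i\ge i_0}i^{-1.2})$. Finally, $w(U+V)=2|X(t_0)||X(1/t_0)|/t_0$ has mean $O(K)$. So $\PP(\G)\ge1-\varepsilon$ if $i_0$ and $C'$ are large enough.

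Assertion (a) follows from the bound $2L$. On a cell adjacent to a node of index $i$, other than an end cell, (ii) and (iii) give $\omega_j\le2\ell j/K-i^{1.6}+O(i^{1.53})$, while $\min\{j,K-j\}^{1/3}\ll i^{4/3}$. On the end cells, $\omega_j\le2\ell j/K+O(i_0^4)$. This proves (b).

For (c), fix cell counts $n_c$ compatible with (i), and let $m_c=\ell L_c/K$, where $L_c$ is the length of the cell $c$. Thus $n_c=m_c+O(m_c^{0.51})$. The $\W$-probability of these counts is the integral, over a unit cube of node values, of
\[
 \sqrt{2\pi\ell}\,\prod_c\frac{1}{\sqrt{2\pi m_c}}\exp\Big(-\frac{(n_c-m_c+O(1))^2}{2m_c}\Big).
\]
Their multinomial probability is $\ell!\,e^\ell\ell^{-\ell}\prod_ce^{-m_c}m_c^{n_c}/n_c!$. By Stirling's formula, the logarithm of the ratio of the two probabilities is $O(1+\sum_cm_c^{-0.47})=O(1)$. Given the cell counts, the rule places the balls just as $\mu_{K,\ell}$ does. Assertion (c) now follows from \eqref{density} and (iv).
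\end{proof}

We have now assembled everything needed for \eqref{result}.

\begin{theorem}\label{main}
For each $k\ge1$, there is $c(k)>0$ such that, for all $N$ sufficiently large in terms of $k$, every $k$-coloring of the positive integers up to $\sqrt N$ has at least $c(k)\Phi(N)$ distinct products $ab$ in which $a$ and $b$ are distinct integers of the same color with $\Omega(a)=\Omega(b)$. Consequently, for every fixed $k\ge3$,
\[
 B_k(N)\asymp_k\frac{N}{(\log N)^\delta(\log\log N)^\gamma}.
\]
\end{theorem}

\begin{proof}
By Lemma \ref{upper}, only the first assertion needs proof. All constants may now depend on $k$. Let $C$ be given by Lemma \ref{transfer} with $\varepsilon=c_k/(4k^2)$. Choose a large integer $j_0$, then a larger integer $C_1$, and put
\[
 K=\lfloor\lg\log N\rfloor-C_1,\qquad\ell=\lfloor\kappa(K)/2\rfloor .
\]

We turn $U$ into a random integer $a\le\sqrt N$. First form $\mathbf x$ by Lemma \ref{transfer}. For each $j$, choose $x_j$ primes independently from $\mathcal P_{j+j_0}$, with probabilities proportional to $1/p$, and let $a_0$ be the product of all $\ell$ primes chosen. If $a_0\le N^{1/10}$, choose a prime $p$ uniformly from $(\sqrt N/(2a_0),\sqrt N/a_0]$, and put $a=a_0p$. Otherwise, put $a=1$. An independent run of the same procedure turns $V$ into $\mathbf y$, $b_0$, $q$, and $b$.

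Let $A_i$ be the set of paths for which the procedure produces color $i$ with probability at least $1/k$. These local sets cover all paths. By Lemma \ref{ramsey}, the integers $a$ and $b$ have the same color with probability at least $c_k/k^2=4\varepsilon$.

Write $m=a_0b_0$. On $\G$, Lemma \ref{transfer}(a) and \eqref{blocks} give $\log m\ll2^{j_0+K}$, so $m\le N^{1/10}$ if $C_1$ is large enough. The probability that $\G$ holds and $m$ is not squarefree is $O(\sum_jj^2/\lambda_{j+j_0-1})$, which is at most $\varepsilon$ if $j_0$ is large enough. Let $\G'$ be the event that $\G$ holds and $m$ is squarefree. On $\G'$, we have $a\ne b$ and $\Omega(a)=\Omega(b)=\ell+1$. So, if $\mathcal B$ is the set of products counted in the theorem, and if $\nu(n)=\PP(\G',\ ab=n)$, then $\sum_{n\in\mathcal B}\nu(n)\ge2\varepsilon$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cauchy}
 |\mathcal B|\gg\Big(\sum_n\nu(n)^2\Big)^{-1}.
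\end{equation}

On $\G$, the product $\prod_j(s_{j+j_0}/\log2)^{x_j+y_j}$ is bounded below, by \eqref{blocks} and Lemma \ref{transfer}(a). So Lemma \ref{transfer}(c) shows that, for any integers $a'$ and $b'$,
\[
 \PP(\G',\ a_0=a',\ b_0=b')\ll K\Big(\frac{\ell!}{K^\ell}\Big)^2\frac{(\log2)^{-2\ell}}{a'b'}
 \ll\frac{K^2e^{-K}(2\log2)^{-2\ell}}{a'b'} .
\]
The last step uses Stirling's formula and $2\ell=K+O(\log K)$. Given $a_0=a'$ and $b_0=b'$, each pair $(p,q)$ has probability $O(a'b'4^K/N)$. Hence, by \eqref{exponents}, the probability that $\G'$ holds and $(a_0,b_0,p,q)$ takes any prescribed value is
\begin{equation}\label{atom}
 \ll\frac{K^2\,4^K}{N\,e^K(2\log2)^{\kappa(K)}}=\frac{2^{\delta K}K^\gamma}{N}\ll\frac1{\Phi(N)} .
\end{equation}

On $\G'$, the primes $p$ and $q$ exceed $m$, so $ab$ determines both $m$ and $\{p,q\}$. Let $r$ be the number of ways to select $\ell$ of the $2\ell$ primes chosen for $a_0$ and $b_0$ so that their product lies in $[a_0/2,2a_0]$. In any quadruple with the same product $ab$ that can occur on $\G'$, the cofactor of $p$ is such a product. So there are at most $2r$ such quadruples, and \eqref{atom} gives
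\begin{equation}\label{collision}
 \sum_n\nu(n)^2=\E\big[\one_{\G'}\,\nu(ab)\big]\ll\frac{\E[\one_{\G}\,r]}{\Phi(N)} .
\end{equation}

It remains to show that $\E[\one_{\G}\,r]\ll1$. Condition on $\mathbf x$, $\mathbf y$, and $\G$, so that the $2\ell$ primes are independent. Consider a selection other than the one giving $a_0$, and let $\mathcal P_{j+j_0}$ be the highest block in which the two selections differ. Both have size $\ell$, so they contain equally many of the first $\omega_j$ primes. For a given $j$, there are therefore $O(2^{\omega_j}/\sqrt{\omega_j+1})$ such selections. Fix all the primes except one in that block at which the selections differ. The remaining prime must lie in an interval of the form $[t,4t]$, which has probability $O(2^{-j})$ by \eqref{blocks}.

The function $2^x/\sqrt{x+1}$ is increasing for $x\ge0$, and the upper bound for $\omega_j$ in Lemma \ref{transfer}(b) is $\gg j$. Since $2\ell\le K+\frac12\lg K$, the conditional expectation of $r$ is
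\[
 \ll1+\sum_{j=1}^K\frac{2^{\omega_j-j}}{\sqrt{\omega_j+1}}
 \ll1+\sum_{j=1}^K\frac{K^{j/(2K)}}{\sqrt j}\,2^{-\min\{j,K-j\}^{1/3}}\ll1 .
\]
In the last step, we used the inequality $K^{j/K}\le1+j$, which follows from the convexity of $x\mapsto K^x$ on $[0,1]$. Together with \eqref{cauchy} and \eqref{collision}, this gives $|\mathcal B|\gg\Phi(N)$.
\end{proof}

\begin{example}
Take $N=x^2$, and let $M(x)$ be the number of distinct entries in the $x\times x$ multiplication table. Theorem \ref{main}, Lemma \ref{upper}, and Ford's estimate for $M(x)$ show that, for each fixed $k\ge2$,
\[
 \min_{A_1\cup\cdots\cup A_k=\{1,\ldots,x\}}|A_1A_1\cup\cdots\cup A_kA_k|\asymp_k\frac{M(x)}{(\log\log x)^{\gamma-3/2}},
\]
where $\gamma-\frac32=0.2643\ldots$. In particular, $\{1,\ldots,x\}$ can be split into two sets whose product sets together contain only $o(M(x))$ integers. Also, two integers $a,b\le x$ with $\Omega(a)=\Omega(b)$ have the same color in Example \ref{coloring}. So the set
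\[
 \{ab:\ a,b\le x,\ \Omega(a)=\Omega(b)\}
\]
has size $\asymp\Phi(x^2)$, and under every $k$-coloring a proportion $\gg_k1$ of its elements are monochromatic products.
\end{example}

\section{Conclusion}

Theorem \ref{main} determines the order of $B_k(N)$ for every fixed $k\ge3$. Its lower bound also holds for $k=2$, but the coloring in Example \ref{coloring} uses three colors, and we do not claim that $\Phi(N)$ is the order of $B_2(N)$.

The induction in Lemma \ref{ramsey} gives constants that decrease very rapidly. What is the true rate at which $\liminf_{N\to\infty}B_k(N)/\Phi(N)$ decreases with $k$?

Does $B_3(N)$ admit an asymptotic formula with an oscillating factor, of the kind found by Green and Sawhney \cite{GS} for permutations?

What is the least number of integers up to $N$ that are products of three factors of the same color? Our approach would require a version of Lemma \ref{ramsey} for three paths.

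\subsection*{AI disclosure}
This paper, including its proofs, was produced by an AI system. It has not been refereed.

\end{document}
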